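\documentclass[reqno,12pt,oneside]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Leb}{\operatorname{Leb}}
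\newcommand{\II}{\mathrm{II}}
\newcommand{\III}{\mathrm{III}}

\begin{document}

\title[Analytic circle diffeomorphisms of every Krieger type]{Every Krieger type occurs for analytic circle diffeomorphisms with any non-Herman rotation number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A real-analytic circle diffeomorphism whose rotation number lies in Yoccoz's set $\cH$ is analytically conjugate to a rotation, and so preserves a probability measure equivalent to Lebesgue measure. What can happen to Lebesgue measure for the remaining irrational rotation numbers? We show that, for each $\alpha\notin\cH$, every non-singular product odometer is orbit equivalent to an analytic diffeomorphism with rotation number $\alpha$. In particular, some of these diffeomorphisms have an infinite $\sigma$-finite absolutely continuous invariant measure, and some have no $\sigma$-finite one at all. The proof rests on a criterion for orbit equivalence to a product odometer.
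\end{abstract}

\maketitle

\section{Introduction}

This paper is about the action of \emph{real-analytic circle diffeomorphisms} on the Lebesgue measure class. All circle maps below preserve orientation and have irrational rotation number.

A $C^2$ diffeomorphism of this kind is ergodic with respect to Lebesgue measure, by a theorem of Katok and Herman \cite{He}. Hence it has, up to scaling, at most one non-zero $\sigma$-finite absolutely continuous invariant measure. It is of type $\II_1$ if this measure is finite, of type $\II_\infty$ if it is infinite, and of type $\III$ if there is none. Krieger's ratio set divides the last case into the types $\III_\lambda$, $0\le\lambda\le1$.

For smooth maps much is known. Katznelson constructed $C^\infty$ diffeomorphisms of types $\II_\infty$ and $\III$ in \cite{K1}. In \cite{K2} he showed that every product odometer is orbit equivalent to a $C^\infty$ circle diffeomorphism. Hawkins and Schmidt \cite{HS} found $C^2$ examples of type $\III_1$ for each rotation number of unbounded type, and Matsumoto \cite{Ma} found $C^\infty$ examples of all types for each Liouville rotation number. Critical points remove this variety: de Faria and Guarino \cite{dFG} proved that multicritical circle maps, among them all analytic homeomorphisms with a critical point, are of type $\III$.

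For analytic diffeomorphisms, examples with singular invariant measure go back to Arnold \cite{Ar} and Herman \cite{He}. Their rotation numbers are produced by the construction and are not prescribed. For a prescribed rotation number, the sharpest result we know is due to Yoccoz \cite{Y}. He identified the set $\cH$ of those $\alpha$ for which all analytic diffeomorphisms with rotation number $\alpha$ are \emph{analytically} linearizable. This leaves two questions. Does the failure of analytic linearization for $\alpha\notin\cH$ always reach the level of measure theory? And which types occur? We know of no earlier analytic example of type $\II_\infty$, or of type $\III_\lambda$ with $\lambda<1$, for any rotation number. Both questions are answered by the following result.

\begin{maintheorem}\label{thmA}
Let $\alpha\notin\cH$ be irrational. Every product odometer is orbit equivalent to a real-analytic circle diffeomorphism with rotation number $\alpha$, acting on Lebesgue measure. In particular, there are such diffeomorphisms of type $\II_\infty$ and of type $\III_\lambda$ for each $0\le\lambda\le1$.
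\end{maintheorem}

Neither the set of rotation numbers nor the class of odometers can be enlarged. For $\alpha\in\cH$ only type $\II_1$ occurs, by Yoccoz's theorem. For $\alpha\notin\cH$ the partial quotients are unbounded, and then every $C^2$ diffeomorphism with rotation number $\alpha$ is orbit equivalent to a product odometer \cite{K2}. Thus Theorem \ref{thmA} completes the list of orbit equivalence classes of analytic circle diffeomorphisms, for each irrational rotation number. It also gives two ergodic-theoretic descriptions of $\cH$.

\begin{coro}
For irrational $\alpha$ the following are equivalent.
\begin{enumerate}
\item[(i)] $\alpha\in\cH$.
\item[(ii)] Every analytic diffeomorphism with rotation number $\alpha$ has a non-zero $\sigma$-finite absolutely continuous invariant measure.
\item[(iii)] No analytic diffeomorphism with rotation number $\alpha$ has an infinite $\sigma$-finite absolutely continuous invariant measure.
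\end{enumerate}
\end{coro}

There is a local version, in which the Brjuno condition replaces $\cH$. It is sharp as well, by the local linearization theorem in \cite{Y}.

\begin{maintheorem}\label{thmB}
If $\alpha$ is not a Brjuno number, the diffeomorphisms of Theorem \ref{thmA} can be chosen holomorphic on any given horizontal strip, and as close to the rotation by $\alpha$ on that strip as we wish.
\end{maintheorem}

Our construction resembles the mechanism of \cite{dFG}, which develops a criterion from \cite{K1}. There one finds, at infinitely many scales and in every atom of the dynamical partition, families of intervals of definitely different lengths that are matched by iterates with bounded distortion. In \cite{dFG} a critical point forces these families to exist. Here we insert them on purpose, with prescribed ratios of lengths. If they nearly fill the atoms and the errors are summable, then the ratios determine the orbit equivalence class. The use of such product structures goes back to \cite{K2}.

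To insert the families we undo renormalization by cutting and regluing an annulus. This surgery is due to Yoccoz \cite{Y}. Other flexible constructions of analytic dynamics, in which the rotation number is chosen along the way, are due to P\'erez-Marco \cite{PM} and Ch\'eritat \cite{Ch}. Two things are new here. We reglue flows of trigonometric polynomials of growing degree, whose speed on the real line has any desired distribution. And we show that the bare assumption $\alpha\notin\cH$ leaves room for this at infinitely many levels, while all other levels contribute summable distortion.

\subsection*{Brief summary}
Section \ref{secprel} recalls orbit equivalence and the set $\cH$, and codes a diffeomorphism by its renormalizations. An orbit equivalence criterion is proved in Section \ref{seccrit}. In Section \ref{secproof} we choose the widths of the strips and the vector fields, and deduce Theorems \ref{thmA} and \ref{thmB}. The regluing estimate is proved in Appendix \ref{app}.

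\section{Preliminaries}\label{secprel}

\subsection{Orbit equivalence}
Two non-singular automorphisms are \emph{orbit equivalent} if some isomorphism of their measure classes sends orbits onto orbits, modulo null sets. Let $p_j$, $j\ge1$, be probability vectors with positive entries on finite sets $\cA_j$, and assume that $\bigotimes p_j$ has no atoms. The \emph{product odometer} with data $(p_j)$ is the adding machine on $(\prod\cA_j,\bigotimes p_j)$. It is ergodic, and its orbit relation is the tail relation modulo a null set. We allow some $\cA_j$ to be singletons, which changes nothing. Product odometers of type $\II_\infty$ and of each type $\III_\lambda$ exist \cite{Mo,AW,HO}.

We need the classification of Dye and Krieger \cite{Dye,Kr}; see \cite{HO} for an exposition.

\begin{theorem}\label{krieger}
Consider two ergodic non-singular automorphisms of non-atomic standard measure spaces. If both are of type $\II_1$, they are orbit equivalent. If neither is, they are orbit equivalent if and only if their associated flows are isomorphic.
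\end{theorem}

The associated flow depends only on the orbit relation. It does not change when the relation is restricted to a set of positive measure, or multiplied by an ergodic probability-preserving relation. This gives the only consequence that we use.

\begin{coro}\label{absorb}
Let $f$ and $O$ be as in Theorem \ref{krieger}, with $O$ not of type $\II_1$. Suppose that the orbit relation of $f$, restricted to some set of positive measure, is isomorphic to the product of the orbit relation of $O$ with an ergodic probability-preserving relation. Then $f$ and $O$ are orbit equivalent.
\end{coro}

\begin{proof}
The flows are isomorphic. Moreover $f$ is not of type $\II_1$, since an equivalent finite invariant measure for $f$ would restrict and then project to one for $O$.
\end{proof}

\subsection{The Herman--Yoccoz condition}
For irrational $\alpha=\alpha_0\in(0,1)$, write
\[
\frac1{\alpha_n}=a_n+\alpha_{n+1},\qquad \ell_n=\log\frac1{\alpha_n},\qquad
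\cB(\alpha_n)=\sum_{k\ge n}\alpha_n\cdots\alpha_{k-1}\,\ell_k ,
\]
where $a_n\ge1$ is an integer and $0<\alpha_{n+1}<1$. Note that $\alpha_n\alpha_{n+1}<1/2$. The number $\alpha$ is \emph{Brjuno} if $\cB(\alpha)<\infty$. Define
\[
r_n(x)=\begin{cases} e^x & \text{if } x\le\ell_n,\\ e^{\ell_n}(x-\ell_n+1)&\text{if } x\ge\ell_n.\end{cases}
\]
Following \cite{Y}, $\alpha\in\cH$ means that for every $m\ge0$ there is $n\ge m$ with
\[
r_{n-1}\circ\dots\circ r_m(0)\ge\cB(\alpha_n).
\]
This forces $\alpha$ to be Brjuno. Each $r_n$ is increasing and convex. Comparing it with its tangent lines, we find for $x\ge0$ that
\begin{equation}\label{rn}
x+1\le r_n(x)\le e^x,\qquad\text{and}\qquad r_n(x)\ge\sqrt2\,x\ \text{ if }\ \alpha_n\le 1/\sqrt2 .
\end{equation}

\subsection{Chains of renormalizations}\label{secchains}
A \emph{lift} is an increasing real-analytic diffeomorphism of $\R$ commuting with $x\mapsto x+1$. Let $G$ be a lift with rotation number $\alpha_{n+1}$. A \emph{link over $G$} at level $n$ is a pair $(F,h)$ of increasing analytic diffeomorphisms of $\R$ such that
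\begin{equation}\label{link}
h(0)=0,\qquad h(x+1)=G(h(x))+a_n,\qquad h(F(x))=h(x)+1 .
\end{equation}
If $h$ satisfies the first two conditions, the third defines $F$. This $F$ is a lift, because $G+a_n$ commutes with the unit translation. Its rotation number is $\alpha_n$, because $h(x)/x\to1/\alpha_n$ as $x\to\infty$.

A link over $G$ always exists. Indeed, the quotient of $\R$ by the fixed point free map $G+a_n$ is a compact analytic one-manifold, hence is analytically diffeomorphic to $\R/\Z$.

A \emph{chain} is a sequence $(F_n,h_n)_{n\ge0}$ in which $(F_n,h_n)$ is a link over $F_{n+1}$ at level $n$. Given a chain and $x=x_0\in[0,1)$, define digits $d_n\in\{0,\dots,a_n\}$ and points $x_n\in[0,1)$ by
\[
h_n(x_n)=d_n+x_{n+1}.
\]
For $m\le n$ let $\Phi_{m,n}$ be the map $x_m\mapsto x_n$ of $[0,1)$. A \emph{branch} of $\Phi_{m,n}$ is a non-empty interval obtained by fixing $d_m,\dots,d_{n-1}$. These intervals play the role of the atoms of the dynamical partitions. We have
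\[
h_n\big([0,1)\big)=[0,a_n+F_{n+1}(0)),\qquad h_n\big([0,F_n(0))\big)=[0,1).
\]
By induction, $\Phi_{m,n}$ maps each branch diffeomorphically either onto $[0,1)$ or onto $[0,F_n(0))$. We call the branch \emph{long} or \emph{short} accordingly. On passing from $n$ to $n+1$, a long branch splits into $a_n$ long branches and one short branch, and a short branch becomes long. So there are never more short branches than long ones.

\begin{lemma}\label{tail}
For each $m$, the lengths of the branches of $\Phi_{m,n}$ tend uniformly to zero as $n\to\infty$. Outside a countable set, two points $x,x'\in[0,1)$ lie in the same orbit of $F_0$ on $\R/\Z$ if and only if $x_n=x'_n$ for some $n$.
\end{lemma}

\begin{proof}
Let $\mu_n$ be the lift to $\R$ of the invariant probability measure of $F_n$. It has full support by Denjoy's theorem. By \eqref{link} and unique ergodicity, $(h_n)_*\mu_n=\alpha_n\mu_{n+1}$. So each branch of $\Phi_{m,n}$ has $\mu_m$-measure at most $\alpha_m\cdots\alpha_{n-1}$, which proves the first assertion.

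The map $h_n$ conjugates the group generated by $F_n$ and the unit translation to the corresponding group for $F_{n+1}$. Hence $x_n=x_n'$ implies that $x$ and $x'$ are in the same orbit.

For the converse it is enough to treat $x'=F_0(x)$ mod $1$. Suppose that $x_n'=F_n(x_n)$ mod $1$. If $x'_n=F_n(x_n)$, then $x'_{n+1}=x_{n+1}$. Otherwise $x'_n=F_n(x_n)-1$, and \eqref{link} gives $x_{n+1}=F_{n+1}(x'_{n+1})$ mod $1$. This is the same situation one level deeper, with the two points exchanged. If the sequences never merge, the second case occurs at every level. Then $x_n<F_n(0)$ for odd $n$, and $x_n\ge F_n^{-1}(1)$ for even $n$. For odd $n$ this gives $d_n=0$. For even $n$ we get $h_n(x_n)\ge a_n-1+F_{n+1}(0)$ and $x_{n+1}<F_{n+1}(0)$, so $d_n=a_n$. At most one point has these digits, and we discard its orbit.
\end{proof}

\section{An orbit equivalence criterion}\label{seccrit}

Let $(F_n,h_n)$ be a chain, and let $(p_j)$ be the data of a product odometer.

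\medskip
\noindent{\sl Standing Hypothesis.} There are levels $n_1<n_2<\cdots$, integers $M_j\ge2$ and numbers $\sigma_j>0$ with $\sum\sigma_j<\infty$ such that the following holds. For each $j$, the map $\Phi_{n_j,n_{j+1}}$ has pairwise distinct long branches $I_j(b,i)$, indexed by $b\in\cA_j$ and $1\le i\le M_j$, with
\begin{equation}\label{SH}
e^{-\sigma_j}\frac{M_j}{p_j(b)}\ \le\ D\Phi_{n_j,n_{j+1}}\ \le\ e^{\sigma_j}\frac{M_j}{p_j(b)}\qquad\text{on } I_j(b,i).
\end{equation}

\begin{theorem}\label{crit}
If the standing hypothesis holds and the odometer with data $(p_j)$ is not of type $\II_1$, then the circle diffeomorphism induced by $F_0$ is orbit equivalent to this odometer.
\end{theorem}

\begin{proof}
Let $\Omega=\prod_j\big(\cA_j\times\{1,\dots,M_j\}\big)$. Give it the product measure $\mathbb P$ in which the letter $(b,i)$ at position $j$ has weight $p_j(b)/M_j$. Fix a long branch $C$ of $\Phi_{0,n_1}$. For a word $\omega=(\omega_1,\dots,\omega_k)$ put
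\[
C(\omega)=\{x\in C:\ x_{n_j}\in I_j(\omega_j)\text{ for }1\le j\le k\}.
\]
This is a long branch of $\Phi_{0,n_{k+1}}$. By \eqref{SH} and the mean value theorem, there is $c>1$, independent of $k$ and $\omega$, such that
\begin{equation}\label{cyl}
c^{-1}\,\mathbb P[\omega]\le|C(\omega)|\le c\,\mathbb P[\omega],
\end{equation}
where $[\omega]$ is the cylinder of $\omega$ in $\Omega$.

Let $E$ be the set of points that lie in some $C(\omega)$ for words of every length. Sum \eqref{cyl} over the extensions of $\omega$ of a given length, and let that length tend to infinity. We find that \eqref{cyl} also holds with $\Leb(E\cap C(\omega))$ in the middle. The coding map $E\to\Omega$ is Borel, and it is injective by Lemma \ref{tail}. It therefore identifies $\Leb|_E$ with a measure equivalent to $\mathbb P$. In particular $\Leb(E)>0$.

For $x,x'\in E$, the codes agree from some position on if and only if $x_n=x'_n$ for some $n$, again because branches shrink to points. By Lemma \ref{tail}, the orbit relation of $F_0$ on $E$ is thus isomorphic to the tail relation of $(\Omega,\mathbb P)$. The latter is the product of the tail relation of $\bigotimes p_j$ with the tail relation of a product of uniform measures. Corollary \ref{absorb} applies.
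\end{proof}

\begin{remark}
Take $p_j=(\frac13,\frac23)$ for all $j$. Then a long branch of $\Phi_{0,n_j}$ contains two equally numerous families of intervals, and any interval of one family is carried onto any interval of the other by an iterate with derivative close to $2^{\pm1}$, as long as the distortion of $\Phi_{0,n_j}$ on that branch is small. This is the configuration from which \cite[\S3]{dFG} excludes $\sigma$-finite measures, by looking near a density point. Bounded distortion is enough for that purpose. It is the summability of the $\sigma_j$ that prevents any further ratios from appearing.
\end{remark}

\section{Proof of Theorems \ref{thmA} and \ref{thmB}}\label{secproof}

Write $S(\Delta)=\{z\in\C:\ 2\pi|\im z|<\Delta\}$. Let $\cD(\alpha,\Delta)$ be the set of lifts with rotation number $\alpha$ that extend holomorphically to $S(\Delta)$ with $|F(z)-z|\le2$. For such $F$, the $k$-th Fourier coefficient of $F-\mathrm{id}$ has modulus at most $2e^{-|k|\Delta}$. Also $F-\mathrm{id}$ takes the value $\alpha$ somewhere on $\R$. Hence
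\begin{equation}\label{fourier}
|F(z)-z-\alpha|\le14\,e^{2\pi|\im z|-\Delta}\qquad\text{if } 2\pi|\im z|\le\Delta-1 .
\end{equation}
For large $\Delta$ it follows that $|DF-1|\le1/2$ on $\R$, so $\cD(\alpha,\Delta)$ is compact for locally uniform convergence.

We shall build each link from the time-one map of a vector field.

\begin{definition}\label{adm}
Let $\Delta'\ge\Delta\ge100$ and $\eta=1/\Delta$. Let $X$ be a $1$-periodic entire function, positive on $\R$, and put $L(x)=\int_0^x dt/X(t)$. We call $X$ \emph{$(\alpha,\Delta,\Delta')$-admissible} if $L(1)=1/\alpha$ and one of the following holds.
\begin{enumerate}
\item[(a)] $X\equiv\alpha$ and $(\Delta+6)/\alpha\le\Delta'-10\log\Delta$.
\item[(b)] $|X|\le\eta/100$ on $S(\Delta+6)$. Moreover, $X$ has no zeros in the rectangle $U=\{|\re z|<\eta\}\cap S(\Delta+6)$, and the holomorphic extension of $L$ to $U$ satisfies $2\pi|\im L|\le\Delta'-10\log\Delta$.
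\end{enumerate}
\end{definition}

\begin{prop}[Regluing]\label{glue}
There is an absolute constant $\Delta_*$ with the following property. Let $\Delta\ge\Delta_*$, let $X$ be $(\alpha_n,\Delta,\Delta')$-admissible, and let $G\in\cD(\alpha_{n+1},\Delta')$. Then there is a link $(F,h)$ over $G$ such that $F\in\cD(\alpha_n,\Delta)$ and $h=L\circ\Psi$ near $[0,1]$. Here $\Psi$ is real on the real axis, and is holomorphic with $|\Psi(z)-z|\le\Delta^{-4}$ on
\[
\{-\eta/5<\re z<1+\eta/5\}\cap S(\Delta).
\]
In case {\rm(b)} we also have $F(0)\le1/\Delta$.
\end{prop}

The proof is postponed to Appendix \ref{app}. By Cauchy's estimate, the link satisfies
\begin{equation}\label{Dh}
Dh=\frac{D\Psi}{X\circ\Psi},\qquad|\log D\Psi|\le\frac1\Delta\qquad\text{on }[0,1].
\end{equation}

\subsection{First step: the widths}
This is the only place where the assumption $\alpha\notin\cH$ is used. Put $K_j=20\cdot81^j$ for $j\ge1$.

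\begin{lemma}\label{widths}
Let $\alpha\notin\cH$, and let $D$ be sufficiently large. There are a level $m\ge0$, an increasing sequence $(\Delta_n)_{n\ge m}$ with $\Delta_m=D$, and infinitely many \emph{marked} levels $m\le n_1<n_2<\cdots$ such that:
\begin{enumerate}
\item[(i)] if $n=n_j$, then $K_j\le\Delta_n$, $\ \ell_n\ge6K_j\Delta_n$ and $\Delta_{n+1}=\exp(3K_j\Delta_n)$;
\item[(ii)] if $n\ge m$ is not marked, then $\Delta_{n+1}=e^{\ell_n}\big((\Delta_n-\ell_n)^++20\log\Delta_n\big)$;
\item[(iii)] $\sum_{n\ge m}(\log\Delta_n)/\Delta_n\le1/80$.
\end{enumerate}
If $\alpha$ is not Brjuno, we may take $m=0$.
\end{lemma}

\begin{proof}
Since $\alpha\notin\cH$, there is a sequence $R_n$, starting from the value $0$ at some level, with
\begin{equation}\label{bad}
R_{n+1}=r_n(R_n)\qquad\text{and}\qquad R_n<\cB(\alpha_n)
\end{equation}
from that level on. It tends to infinity by \eqref{rn}. Take $D\ge K_1$, and choose $m$ with $R_m\ge100K_1D$. If $\alpha$ is not Brjuno, every $\cB(\alpha_n)$ is infinite, so we may instead take $m=0$ and $R_0=100K_1D$.

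Define $\Delta_n$ recursively, starting from $\Delta_m=D$. Suppose that $j-1$ levels before $n$ have been marked. If $\ell_n\ge6K_j\Delta_n$, mark $n$ and use the formula in (i). Otherwise use the formula in (ii). In either case $\Delta_{n+1}\ge r_n(\Delta_n)$. One of any two consecutive $\alpha_n$ is below $1/\sqrt2$. So \eqref{rn} shows that the sequence increases and that $\Delta_{n+2}\ge\sqrt2\,\Delta_n$. This gives (iii) for large $D$.

It remains to prove that the marking never stops, and that $K_j\le\Delta_{n_j}$. Set $N=m$ if $j=1$, and $N=n_{j-1}+1$ otherwise. We show by induction on $j$ that
\begin{equation}\label{invariant}
\Delta_N\ge K_j,\qquad R_N\ge100K_j\Delta_N ,
\end{equation}
and that $n_j$ exists. For $j=1$, \eqref{invariant} holds by our choices. Assume \eqref{invariant}, and write $K=K_j$.

\smallskip
\emph{The level $n_j$ exists.} Suppose that no level $n\ge N$ is marked. Put
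\[
y_n=\alpha_N\cdots\alpha_{n-1}\Delta_n,\qquad b_n=\alpha_N\cdots\alpha_{n-1}\ell_n,\qquad e_n=20\,y_n\frac{\log\Delta_n}{\Delta_n}.
\]
The formula in (ii) reads $y_{n+1}=y_n-\min(y_n,b_n)+e_n$. By (iii) we get $y_n\le2y_N$ and $\sum e_n\le y_N$. Hence $\sum_{n\ge N}\min(y_n,b_n)\le2y_N$. As no level is marked, $b_n\le6Ky_n$, and so $b_n\le6K\min(y_n,b_n)$. Therefore
\[
\cB(\alpha_N)=\sum_{n\ge N}b_n\le12K\Delta_N<R_N,
\]
contradicting \eqref{bad}.

\smallskip
\emph{We have $R_n\ge50K\Delta_n$ for $N\le n\le n_j$.} Suppose that this holds up to some level $n<n_j$. Then $\ell_n<6K\Delta_n\le R_n/2$, so $R_{n+1}\ge e^{\ell_n}(R_n-\ell_n)$, and
\[
\frac{\Delta_{n+1}}{R_{n+1}}\le\frac{(\Delta_n-\ell_n)^++20\log\Delta_n}{R_n-\ell_n}
\le\frac{\Delta_n}{R_n}\Big(1+40\frac{\log\Delta_n}{\Delta_n}\Big).
\]
By (iii), the product of all the factors in parentheses is less than $2$. The claim follows from \eqref{invariant}.

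\smallskip
\emph{The induction continues.} At $n=n_j$, both $R_n$ and $\ell_n$ are at least $6K\Delta_n$. Thus
\[
R_{n+1}\ge r_n(6K\Delta_n)=e^{6K\Delta_n}=\Delta_{n+1}^2 .
\]
Since $\Delta_{n+1}=e^{3K\Delta_n}\ge100K_{j+1}$, we obtain \eqref{invariant} for $j+1$.
\end{proof}

\subsection{Second step: the vector fields}
We increase $D$ whenever needed, always by an absolute amount. At unmarked levels we use fields that are almost constant on the real line.

\begin{lemma}\label{neutral}
For each unmarked $n\ge m$ there is an $(\alpha_n,\Delta_n,\Delta_{n+1})$-admissible field $X_n$ with $|\log(X_n/\alpha_n)|\le1/\Delta_n$ on $\R$.
\end{lemma}

\begin{proof}
We drop the index $n$, and write $\Delta'=\Delta_{n+1}$ and $\Lambda=\log\Delta$. If $\ell\le2\Lambda$, then $\Delta'\ge e^\ell(\Delta+18\Lambda)$, and $X\equiv\alpha$ satisfies (a).

If $\ell>2\Lambda$, put $y=(\Delta-\ell)^++2\Lambda$ and $\rho=e^{-y}\le\Delta^{-2}$. Take
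\[
X(z)=\frac{\alpha\,(1+\rho\cos2\pi z)}{\sqrt{1-\rho^2}} .
\]
Then $L(1)=1/\alpha$, and the bound on $\R$ holds. Since $\alpha\le\Delta^{-2}$ and $\alpha\rho e^\Delta\le\Delta^{-2}$, we have $|X|\le2(1+e^6)\Delta^{-2}\le\eta/100$ on $S(\Delta+6)$.

On $U$ we have $\re\cos2\pi z\ge\frac14e^{2\pi|\im z|}$. So $X$ has no zeros there, and integration along vertical segments gives
\[
2\pi|\im L|\le\frac1\alpha\int_0^\infty\frac{dt}{1+\rho e^t/4}=\frac1\alpha\log\Big(1+\frac4\rho\Big)\le e^\ell(y+2)\le\Delta'-10\Lambda .
\]
Thus (b) holds.
\end{proof}

At marked levels we prescribe the distribution of the speed.

\begin{definition}\label{profile}
Let $p$ be a probability vector on $\cA$, and let $0<\delta\le2/3$. A \emph{profile} for $p$ with \emph{tolerance} $\delta$ is a real trigonometric polynomial $Y$ of period $1$ with the following properties. It is non-negative on $\R$ and has a real zero. Moreover, there are disjoint sets $J_b\subset[0,1]$, $b\in\cA$, each a union of at most two compact intervals, such that
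\[
|J_b|\ge(1-\delta)p(b),\qquad|\log(Y/p(b))|\le\delta\ \text{ on }J_b .
\]
The profile has \emph{complexity at most $K$} if $\min p\ge1/K$, if $|Y(z)|\le Ke^{2\pi K|\im z|}$ on $\C$, and if $|Y(z)|\ge1/K$ whenever $|\re z|\le1/K$.
\end{definition}

\begin{lemma}\label{profiles}
\begin{enumerate}
\item[(i)] Every $p$ has profiles of finite complexity with any given tolerance.
\item[(ii)] For each $j\ge1$, the trivial vector $p=(1)$ has a profile with tolerance $2\cdot3^{-j}$ and complexity at most $K_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Choose disjoint compact intervals $J_b\subset(0,1)$ of lengths $(1-\delta)p(b)$. Take a continuous periodic function that equals $\sqrt{p(b)}$ near $J_b$ and is negative somewhere. Approximate it uniformly by a real trigonometric polynomial, and let $Y$ be the square of that polynomial. Since $Y$ has finitely many complex zeros modulo $\Z$, a small real translation of the variable makes it zero-free on the line $\re z=0$. As $|Y|\to\infty$ when $|\im z|\to\infty$, it is then bounded away from zero on a vertical strip around that line.

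(ii) Let $k=81^j$, which is odd, and take $Y(z)=1-\sin^{2k}\pi z$. For $x\in[0,1]$ we have $\sin^{2k}\pi x\le\exp(-4k(x-\frac12)^2)$. So the set $J=\{x\in[0,1]:|x-\frac12|\ge3^{-j}\}$ gives the stated tolerance. The upper bound on $|Y|$ follows from $|\sin\pi z|\le e^{\pi|\im z|}$.

Now let $z=x+iy$ with $|x|\le1/(20k)=1/K_j$. If $|\sin\pi z|^2\le1/2$, then $|Y(z)|\ge1/2$. Otherwise, the identity $|\sin\pi z|^2=\sin^2\pi x+\sinh^2\pi y$ gives $\sinh^2\pi y>1/4$. The angle between $\sin\pi z$ and the imaginary axis is then at most
\[
|\tan\pi x\,\coth\pi y|\le9|x|<1/(2k).
\]
As $k$ is odd, $\sin^{2k}\pi z$ has negative real part, and $|Y(z)|\ge1$.
\end{proof}

The uniform bound in (ii) matters. We cannot choose which levels are marked, and each marked level needs a profile. The profiles in (ii) will fill the marked levels while we wait for enough room to use a profile from (i).

\begin{lemma}\label{marked}
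Let $n=n_j$, let $Y$ be a profile of complexity at most $K_j$, and put $\varepsilon=\exp(-2K_j\Delta_n)$. For some $s\in(0,\varepsilon]$, the field $X_n=\varepsilon(Y+s)$ is $(\alpha_n,\Delta_n,\Delta_{n+1})$-admissible and satisfies {\rm(b)}.
\end{lemma}

\begin{proof}
We drop the indices. The function $s\mapsto\int_0^1dx/(Y+s)$ is continuous and at most $1/s$. It tends to infinity as $s\to0$, because $Y$ has a real zero. So it takes the value $\varepsilon/\alpha$ at some $s\le\alpha/\varepsilon$, and $\alpha/\varepsilon\le\varepsilon$ because $\ell\ge6K\Delta$. For this $s$ we have $L(1)=1/\alpha$.

Recall that $K\le\Delta$. On $S(\Delta+6)$ we get
\[
|X|\le\varepsilon\big(Ke^{K(\Delta+6)}+1\big)\le2\Delta e^{6-\Delta}\le\eta/100 .
\]
On $U$ we have $|Y+s|\ge1/K-\varepsilon\ge1/(2K)$. Therefore
\[
2\pi|\im L|\le2K(\Delta+6)e^{2K\Delta}\le e^{3K\Delta}-10\log\Delta .\qedhere
\]
\end{proof}

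\subsection{The conclusion}
Let $\alpha\notin\cH$ and let $O$ be a product odometer. If $O$ is of type $\II_1$, the rotation by $\alpha$ is orbit equivalent to it by Theorem \ref{krieger}. So assume that it is not.

For the $i$-th probability vector of $O$, choose a profile with tolerance $2^{-i}$ and finite complexity. Assign it to an index $j(i)$ so large that $K_{j(i)}$ bounds this complexity, with $j(1)<j(2)<\cdots$. To every other index $j$, assign the trivial vector and the profile of Lemma \ref{profiles}(ii). We obtain vectors $p_j$ defining the same odometer $O$. They come with profiles $Y_j$ of complexity at most $K_j$, whose tolerances $\delta_j$ are summable. Lemmas \ref{widths}, \ref{neutral} and \ref{marked} now provide admissible fields $X_n$ for all $n\ge m$.

\medskip
\noindent\emph{Construction of the chain.}
For $N>m$, start with the translation by $\alpha_N$, which belongs to $\cD(\alpha_N,\Delta_N)$. Apply Proposition \ref{glue} at the levels $N-1,N-2,\dots,m$ in turn. For fixed $n$, the resulting maps $F_n$ and $\Psi_n$ range over compact families as $N$ varies. Choose a diagonal subsequence along which they all converge. By the second identity in \eqref{link}, the maps $h_n$ converge locally uniformly on $\R$. Their limits are analytic diffeomorphisms, by that identity and \eqref{Dh}.

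In the limit we have links $(F_n,h_n)$ over $F_{n+1}$ for all $n\ge m$, satisfying all the conclusions of Proposition \ref{glue}. Complete them to a chain with arbitrary links at the levels $m-1,\dots,0$, as in \S\ref{secchains}. Then $F_0$ is a lift with rotation number $\alpha$.

\medskip
\noindent\emph{Verification of the standing hypothesis.}
Fix $j$ and put
\[
\tau=\delta_j+\sum_{n_j\le n\le n_{j+1}}\frac1{\Delta_n}.
\]
These numbers are summable over $j$. Below, the constants in $O(\tau)$ are absolute.

Consider first the marked level $n=n_j$, with $\varepsilon$ and $s$ as in Lemma \ref{marked}. We have $s/p_j(b)\le K_j\varepsilon\le1/\Delta_n$, so
\begin{equation}\label{speed}
e^{-\delta_j}\le\frac{X_n}{\varepsilon\,p_j(b)}\le e^{\delta_j}\Big(1+\frac1{\Delta_n}\Big)\qquad\text{on }J_b .
\end{equation}
Let $L_n$ be the map $L$ associated with $X_n$. The sets $L_n(J_b)\subset[0,1/\alpha_n]$ are disjoint, and each is a union of at most two intervals. By \eqref{speed}, each has total length at least
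\[
T=\frac{(1-\delta_j)\,e^{-\delta_j}}{\varepsilon\,(1+1/\Delta_n)} .
\]
Hence each contains $M=\lceil T-4\rceil\ge2$ intervals $[d,d+1)$ with $d$ an integer and $0\le d<a_n$. Note that $\varepsilon M=e^{O(\tau)}$. The preimages of these intervals under $h_n$ are long branches of $\Phi_{n,n+1}$, and $\Psi_n$ maps them into $J_b$. By \eqref{Dh} and \eqref{speed}, we have found for each $b$ a family of $M$ long branches on which
\begin{equation}\label{first}
D\Phi_{n_j,n_j+1}=e^{O(\tau)}\,\frac{M}{p_j(b)} .
\end{equation}

Next consider the unmarked levels between $n_j$ and $n_{j+1}$. Let $\gamma$ be the product of the $\alpha_n$ over these levels, with $\gamma=1$ if there are none. By \eqref{Dh} and Lemma \ref{neutral}, the map $\Phi_{n_j+1,n_{j+1}}$ has derivative $e^{O(\tau)}/\gamma$ on all of its branches. Say it has $M'$ long and $M''\le M'$ short branches. Their lengths add up to $1$, so
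\[
1=e^{O(\tau)}\,\gamma\,\big(M'+M''F_{n_{j+1}}(0)\big).
\]
The level $n_{j+1}$ is marked, so $F_{n_{j+1}}(0)\le1/\Delta_{n_{j+1}}$. Therefore $\gamma M'=e^{O(\tau)}$, and
\begin{equation}\label{second}
D\Phi_{n_j+1,n_{j+1}}=e^{O(\tau)}M' .
\end{equation}

Follow each branch in \eqref{first} by each of the $M'$ long branches in \eqref{second}. For every $b$ this gives $M_j=MM'$ long branches of $\Phi_{n_j,n_{j+1}}$, all distinct, that satisfy \eqref{SH} with $\sigma_j=O(\tau)$. So the standing hypothesis holds. By Theorem \ref{crit}, the diffeomorphism induced by $F_0$ is orbit equivalent to $O$. This proves Theorem \ref{thmA}.

If $\alpha$ is not Brjuno, take $m=0$ in Lemma \ref{widths}. Then $F_0\in\cD(\alpha,D)$, with $D$ as large as we wish. By \eqref{fourier}, $|F_0(z)-z-\alpha|\le14e^{\Delta-D}$ on $S(\Delta)$ for every $\Delta\le D-1$. This proves Theorem \ref{thmB}. \qed

\appendix

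\section{The regluing estimate}\label{app}

Here we prove Proposition \ref{glue}. The idea, taken from \cite{Y}, is to cut the cylinder $S(\Delta)/\Z$ along a vertical segment and to glue it back with a small twist that commutes with the time-one map of $X$. Write $\alpha=\alpha_n$, $\alpha'=\alpha_{n+1}$ and $a=a_n$. In case (a) put $U=S(\Delta+6)$, so that the bound on $\im L$ holds on $U$ in both cases. The letter $C$ denotes absolute constants, and $\Delta$ is large.

\subsection{The twist}
Let $\varphi^t$ be the local complex flow of $\dot z=X(z)$. Its time-one map $\varphi$ is holomorphic on $S(\Delta+5)$. In case (a) it is the translation by $\alpha$, and in case (b) it moves points by at most $\eta/100$. On the real line, $L$ is an analytic diffeomorphism with
\begin{equation}\label{Lreal}
L(\varphi^t(x))=L(x)+t,\qquad L(x+1)=L(x)+1/\alpha .
\end{equation}
For $z\in U$ put $t(z)=G(L(z))-L(z)-\alpha'$. By admissibility and \eqref{fourier}, $|t(z)|\le14\Delta^{-10}$. Since $|X|\le1$ on $S(\Delta+6)$, the map
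\[
P(z)=\varphi^{t(z)}(z)
\]
is holomorphic on $U\cap S(\Delta+5)$, and $u=P-\mathrm{id}$ satisfies $|u|\le14\Delta^{-10}$ there. For real $x\in U$, \eqref{Lreal} gives
\begin{equation}\label{twist}
L(P(x)+1)=G(L(x))+a .
\end{equation}

\subsection{Uniformization}
Choose a smooth function $\kappa:\R\to[0,1]$ with $|\kappa'|\le5/\eta$ that vanishes on $(-\infty,1-\eta/2]$ and equals $1$ on $[1-\eta/4,\infty)$. On the rectangle $V=\{-\eta/4<\re z<1+\eta/4\}\cap S(\Delta+4)$ define
\[
\chi(z)=z+\kappa(\re z)\,u(z-1),
\]
where the last term is zero wherever $\kappa$ vanishes. By Cauchy's estimate, the differential of $\chi$ is within $C\Delta^{-9}$ of the identity. The map $\chi$ is holomorphic where $|\re z|<\eta/4$ and where $|\re z-1|<\eta/4$, and
\[
\chi(z+1)=P(\chi(z))+1\qquad\text{for }z\in V\text{ with }|\re z|<\eta/4 .
\]
So its Beltrami coefficient extends to a $1$-periodic coefficient $\nu$ on $\C$, which we set equal to zero outside $S(\Delta+4)$. It is symmetric under complex conjugation, and $\|\nu\|_\infty\le C\Delta^{-9}$.

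Let $w$ be the quasiconformal homeomorphism of $\C$ with coefficient $\nu$ such that $w(0)=0$ and $w(z+1)=w(z)+1$. It is obtained by solving the Beltrami equation in the coordinate $e^{2\pi iz}$, and it commutes with conjugation. We claim that
\begin{equation}\label{displace}
|w(z)-z|\le C\Delta^{-8}\qquad\text{on }S(\Delta+5).
\end{equation}
We may assume that $\nu\ne0$ and $z\notin\Z$. For $|\zeta|<1$, let $w_\zeta$ be the normalized solution with coefficient $\zeta\nu/\|\nu\|_\infty$. By the Ahlfors--Bers theorem \cite{AB}, $\zeta\mapsto w_\zeta(z)$ is a holomorphic map from the unit disc to $\C\setminus\Z$. By the Schwarz lemma, the hyperbolic distance from $z$ to $w(z)$ in $\C\setminus\Z$ is at most $C\Delta^{-9}$. The density of this hyperbolic metric at a point $z'$ is at least $C^{-1}/(1+|\im z'|)$. This proves \eqref{displace}. The same bound holds for $w^{-1}$, which has the same dilatation.

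It follows that $\Psi=\chi\circ w^{-1}$ is defined and holomorphic on
\[
V'=\{-\eta/5<\re z<1+\eta/5\}\cap S(\Delta+3).
\]
It is real on the real axis, fixes $0$, and satisfies $|\Psi(z)-z|\le C\Delta^{-8}\le\Delta^{-4}$. Moreover,
\begin{equation}\label{Psi}
\Psi(z+1)=P(\Psi(z))+1\qquad\text{for }z\in V'\text{ with }|\re z|<\eta/5 .
\end{equation}
In case (a), $P$ is defined on the whole strip $S(\Delta+5)$. In that case we apply \eqref{Psi} twice to extend $\Psi$ to $\{-\eta/5<\re z<3\}\cap S(\Delta+3)$, still with $|\Psi(z)-z|\le C\Delta^{-8}$.

\subsection{The link}
Put $h=L\circ\Psi$ near $[0,1]$. It has positive derivative by Cauchy's estimate, and $h(0)=0$. By \eqref{twist} and \eqref{Psi}, $h(x+1)=G(h(x))+a$ for $x$ near $0$. This identity extends $h$ to an increasing analytic diffeomorphism of $\R$. By analyticity, $h=L\circ\Psi$ at all real points of the domain of $\Psi$. As noted in \S\ref{secchains}, $F=h^{-1}\circ(h+1)$ is a lift with rotation number $\alpha$, and $(F,h)$ is a link over $G$.

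It remains to extend $F$ to $S(\Delta)$. Let $z$ belong to
\[
V''=\{-\eta/10<\re z<1+\eta/10\}\cap S(\Delta).
\]
In both cases, the closed disc of radius $\eta/50$ about $\varphi(\Psi(z))$ lies in the domain of $\Psi$. By Rouch\'e's theorem it contains exactly one point $\widetilde F(z)$ with
\[
\Psi(\widetilde F(z))=\varphi(\Psi(z)),
\]
and this point depends holomorphically on $z$. For real $z$ it is real, by uniqueness. Then \eqref{Lreal} gives $h(\widetilde F(z))=h(z)+1$, so $\widetilde F(z)=F(z)$.

By the identity theorem, $\widetilde F(z+1)=\widetilde F(z)+1$ for $z\in S(\Delta)$ with $|\re z|<\eta/10$. Hence $\widetilde F$ extends to a holomorphic map on $S(\Delta)$ that commutes with the unit translation and agrees with $F$ on $\R$. Finally,
\[
|\widetilde F(z)-z|\le\sup_{S(\Delta+6)}|X|+\frac{\eta}{50}+C\Delta^{-8}.
\]
This is at most $2$ in case (a), and at most $\eta=1/\Delta$ in case (b). So $F\in\cD(\alpha,\Delta)$, and in case (b) $F(0)\le1/\Delta$. \qed

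\end{document}
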